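# Algebraic and topological vector bundles on real spheres agree in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_n=\mathbb R[x_0,\dots,x_n]/(\sum x_i^2-1)$. We prove that, for all $n$ and $r$, projective $A_n$-modules of rank $r$ are classified up to isomorphism by real topological vector bundles of rank $r$ on $S^n$. We also classify alternating forms over $A_n$ up to isometry, realize the homotopy groups of spheres by unimodular rows, and prove a comparison theorem for bundles on every smooth real affine quadric.

## 1. Introduction

### Previous results

Put $X_n=\operatorname{Spec}A_n$. Stably, the algebra of $X_n$ agrees with the topology of $S^n=X_n(\mathbb R)$. Fossum [Fo] proved that $K_0(X_n)\to KO(S^n)$ is surjective, and Swan [Sw2] proved that it is bijective. Xie [Xi] computed the Witt groups of $X_n$ and obtained
$$W(X_n)\xrightarrow{\ \cong\ }KO(S^n)\xleftarrow{\ \cong\ }K_0(X_n).$$

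The underlying question, which grew out of [Sw1] (see also [Sw3, Fa1]), concerns the bundles themselves. Does every vector bundle on $S^n$ come from a projective $A_n$-module, and is that module unique?

For rank $r>n$ the answer is yes, by Swan's theorem and Bass–Serre stability. In all ranks it is elementary for $n=1$, due to Barge–Ojanguren [BO] for $n=2$, and due to Fasel [Fa1] for $n=3$. To my knowledge the question was open for every $n\ge4$. Recent classification results over $\mathbb R$, such as [Ler], concern varieties of small dimension.

Over $\mathbb C$, Asok, Bachmann and Hopkins [ABH2] have announced comparison theorems for bundles on even cellular varieties and for maps between complex quadrics. Their argument uses the Bachmann–Hopkins solution of the Wilson space hypothesis. They indicate that much of it extends to fields in which $-1$ is a sum of squares.

### New results

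**Theorem A.** *For all $n,r\ge1$, passage to real points is a bijection*
$$\{\text{projective }A_n\text{-modules of rank }r\}/{\cong}\ \longrightarrow\ \{\text{real vector bundles of rank }r\text{ on }S^n\}/{\cong}.$$

For example, if $n\ge3$, every projective $A_n$-module of rank 2 is free, and those of rank 3 are classified by $\pi_{n-1}(S^3)$.

**Theorem B.** *Let $n\ge1$.*

1. *Isometry classes of nondegenerate alternating forms on projective $A_n$-modules of rank $2r$ correspond bijectively to elements of $\pi_{n-1}(U(r))$.*
2. *For $m\ge3$, the map $\mathrm{Um}_m(A_n)/E_m(A_n)\to\pi_n(S^{m-1})$, from unimodular rows modulo elementary matrices, is surjective. It is bijective if $n\ne2m-2$.*

Part 1 refines Xie's computation of the Witt group $W^2(X_n)$ to a classification up to isometry. We do not treat symmetric forms of fixed rank.

Let $R_k$, for $k\ge1$, be the Rost motive of the anisotropic $k$-fold Pfister form over $\mathbb R$. In particular $R_1$ is the motive of $\operatorname{Spec}\mathbb C$. Say that a smooth projective real variety has *Rost type* if its Chow motive is a sum of Tate twists of $\mathbb Z$ and of the $R_k$. Real quadratic forms are excellent, so all smooth real projective quadrics have Rost type, by a theorem of Rost (see [KM, §7]). So do smooth projective cellular varieties.

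**Theorem C.** *Let $Z'\subset Z$ be smooth projective real varieties of Rost type, with $Z'$ possibly empty. Let $X$ be a smooth affine variety that is $\mathbb A^1$-equivalent to $Z\smallsetminus Z'$, and let $G=SL_r$ or $Sp_{2r}$. Then isomorphism classes of algebraic $G$-bundles on $X$ correspond bijectively to isomorphism classes of topological $G(\mathbb C)$-bundles on $X(\mathbb C)$ with a Real structure in Atiyah's sense.*

This covers smooth affine quadrics of every signature, the affine model $\mathbb P^n\smallsetminus\{\sum x_i^2=0\}$ of $\mathbb{RP}^n$, and Jouanolou devices of projective quadrics.

### Method

The idea of comparing bundles through infinite loop spaces of algebraic cobordism, after separating off the rational part, comes from the programme of Asok, Bachmann, Fasel and Hopkins [AFH, ABH2]. We use no result of [ABH2]. Our proof has two main ingredients.

The first is specific to $\mathbb R$. Anisotropic quadrics are not cellular, and their motivic cohomology differs from its topological counterpart in the degrees that matter. We show that the difference cancels in algebraic cobordism, because the Milnor operations organize it into a Koszul complex (§5).

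The second is a one-sided substitute for the Wilson space hypothesis, which follows from the smoothness of Hilbert schemes of local complete intersections (§3). It suffices to control a tower converging to $BG$ (§6).

## 2. Preliminaries

We work over $\mathbb R$, in the $\infty$-categories of motivic spaces, motivic $S^1$-spectra and motivic spectra. Write $\Sigma^\infty=\sigma\Sigma_s^\infty$ and $\Omega^\infty=\Omega_s^\infty\omega$, where $\sigma\dashv\omega$ relates the two kinds of spectra. Motives are identified with $H\mathbb Z$-modules [RØ]. The letter $\ell$ denotes a prime, and $\rho:S^0\to\mathbb G_m$ is given by $-1$.

An object is *$m$-connective* if its homotopy sheaves vanish below degree $m$. Thus $S^{p,q}$ is $(p-q)$-connective. We freely use Morel's connectivity and simplicial suspension theorems and his theory of strictly $\mathbb A^1$-invariant sheaves [Mo].

A spectrum of either kind is *$q$-effective* if it lies in the localizing subcategory generated by the $\mathbb G_m^{\wedge q}\wedge U_+$ with $U$ smooth. A pointed space $T$ is $q$-effective if $\Sigma_s^\infty T$ is. We write $f_q$ for the $q$-effective cover, $s_q=f_q/f_{q+1}$ for the slice, and $E_{\le w}=E/f_{w+1}E$.

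We quote the following results.

**(Q1)** The functor $\omega$ preserves colimits, connectivity and $q$-effectivity, and slices of motivic spectra are $H\mathbb Z$-modules. The functors $f_q$ preserve connectivity. Connective $q$-effective spectra of either kind are generated under colimits and extensions by the $\mathbb G_m^{\wedge q}\wedge U_+$. See [Lev; BY, §6].

**(Q2)** If $T=S^{p,q}\wedge U_+$ and $p\ge2q\ge4$, then $T\to\Omega^{2,1}\Sigma^{2,1}T$ has $(p-1)$-connective fibre [ABH1, Theorem 1].

**(Q3)** One has $s_iMGL=L_i\otimes\Sigma^{2i,i}H\mathbb Z$, with $L_i$ finitely generated free and $L_0=\mathbb Z$. The fibre $I$ of the unit $\mathbf 1\to MGL$ is connective and 1-effective, and its motive is a sum of motives $\mathbb Z(i)[2i-1]$. See [Ho].

**(Q4)** The mod $\ell$ motive of $K(\mathbb Z(q),2q)$ is a direct sum of Tate motives. For $p>q\ge1$, the rational motive of $K(\mathbb Q(q),p)$ is $\bigoplus_j\mathrm{Sym}^j(\mathbb Q(q)[p])$, with summands dual to the powers of the fundamental class [V2].

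**(Q5)** For $V$ smooth, let $\mathcal F_V(U)$ be the groupoid of finite syntomic $U$-schemes with a map to $V$. It is a commutative monoid under disjoint union. Its motivic group completion is $\Omega^\infty(MGL\wedge V_+)$ [EHKSY, §4.1].

**(Q6)** Let $E$ be connective and killed by a power of $\ell$ and by a power of $\rho$. For every finitely generated field $k/\mathbb R$, the slice filtration on $\pi_j(E)(k)$ is separated [BEØ, Theorem 5.3].

**(Q7)** Taking real points identifies motivic spectra on which $\rho$ is invertible with ordinary spectra [Ba]. The rationalization $E_{\mathbb Q}$ is the sum of $H\mathbb Q\wedge E$ and a spectrum on which $\rho$ is invertible. The second summand vanishes over $\mathbb C$ [CD, §16.2; Ba].

**Lemma 2.1.** *If $J$ is an $m$-connective, $q$-effective $S^1$-spectrum and $q\ge2$, then $J\to\omega\sigma J$ has $(m+q)$-connective cofibre.*

*Proof.* By (Q1) and shifting, it suffices to treat $J=\Sigma_s^\infty T$ with $T=S^{p,q}\wedge U_+$, $m=p-q$ and $p$ large. The functor $\Omega^{2,1}$ lowers connectivity by at most one. Iterating (Q2) therefore shows that $T\to\Omega^\infty\Sigma^\infty T$ has $(p-1)$-connective fibre. The fibre of $T\to\Omega_s^\infty J$ is $(2m-1)$-connective. For large $p$, it follows that $J\to\omega\sigma J$ has $p$-connective cofibre. ∎

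Let $E$ be 1-connective and $G=\Omega^\infty E$. A *principal $G$-fibration* $P'\to P$ is the fibre of a pointed map $P\to BG=\Omega^\infty\Sigma E$. Since $BG$ is connected, $P$ is the bar construction $|P'\times G^\bullet|$.

**Lemma 2.2.** *If $E$ is 1-connective and $q$-effective, then $G=\Omega^\infty E$ is $q$-effective, and every principal $G$-fibration has $q$-effective cofibre.*

*Proof.* Let $L$ be the symmetric monoidal localization of $S^1$-spectra that kills the $q$-effective objects. The 1-connective $S^1$-spectra are the connected commutative monoids in motivic spaces. Hence $J\mapsto L\Sigma_s^\infty(\Omega_s^\infty J)_+$ is a colimit-preserving functor from them to commutative algebras.

For connected $T$, this functor sends $\Sigma_s^\infty T$ to the free commutative algebra on $L\Sigma_s^\infty T$. The objects sent to the unit are closed under colimits and extensions, and they include every $S^{q+1,q}\wedge U_+$. By (Q1) they include $\omega E$. The second assertion follows from the bar construction. ∎

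Let $\mathrm{Re}$ be the realization $U\mapsto U(\mathbb C)$, with values in genuine $C_2$-spaces or $C_2$-spectra [HO]. On spaces it preserves colimits and finite products. It therefore preserves iterated bar constructions, and hence connectivity on both the underlying and the fixed-point spaces.

**Lemma 2.3.** *If $E$ is effective and 1-connective, then $\mathrm{Re}\,\Omega^\infty E\to\Omega^\infty\mathrm{Re}\,E$ is an equivalence. A principal $\Omega^\infty E$-fibration realizes to a fibre sequence*
$$\mathrm{Re}\,P'\to\mathrm{Re}\,P\to\Omega^\infty\Sigma\,\mathrm{Re}\,E.$$

*Proof.* Let $u$ be the forgetful functor from genuine $C_2$-spectra to $S^1$-spectra of $C_2$-spaces. Let $\Delta(E)$ be the cofibre of $\mathrm{Re}(\omega E)\to u\,\mathrm{Re}\,E$. The functor $\Delta$ preserves colimits.

First take $E=H\mathbb Z\wedge U_+$, with $U$ smooth and quasi-projective. Its constituent spaces are $\mathbb Z_{tr}(U_+\wedge(\mathbb P^1)^{\wedge q})$. These are group completions of monoids of symmetric powers. By resolution of singularities and proper excision, they realize to the reduced free abelian groups on $U(\mathbb C)_+\wedge(\mathbb{CP}^1)^{\wedge q}$, compatibly with the bonding maps. The latter form an equivariant $\Omega$-spectrum by the equivariant Dold–Thom theorem [dS]. This is the usual identification of $\mathrm{Re}\,H\mathbb Z$ with Bredon cohomology; see [HO, §4].

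Thus $\Delta(H\mathbb Z\wedge U_+)=0$. Consequently $\Delta$ vanishes on effective $H\mathbb Z$-modules, and in particular on slices of effective spectra.

Next take $T=\mathbb G_m^{\wedge q}\wedge U_+$ with $q\ge2$, and consider
$$\mathrm{Re}\,\Sigma_s^\infty T\to\mathrm{Re}\,\omega\Sigma^\infty T\to u\,\Sigma^\infty\mathrm{Re}\,T.$$
The first map has $q$-connective cofibre by Lemma 2.1. The composite is an underlying equivalence. By the tom Dieck splitting, its cofibre on fixed points is $\Sigma^\infty(\mathrm{Re}\,T)_{hC_2}$, which is $q$-connective. By (Q1), $\Delta$ therefore takes connective $q$-effective spectra to $q$-connective objects.

For $E$ connective and effective, $\Delta(E)\simeq\Delta(f_qE)$ for all $q$, so $\Delta(E)=0$. When $E$ is 1-connective, $\omega E$ is the spectrum of iterated bar constructions on $\Omega^\infty E$. Both assertions follow because $\mathrm{Re}$ preserves bar constructions. ∎

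## 3. Motives of infinite loop spaces

Fix a prime $\ell$ and an integer $w\ge1$. Write $M(-)$ for the mod $\ell$ motive, unreduced in the case of a space.

Let $\mathcal T$ be the class of effective mod $\ell$ motives whose slices $s_q$, for $q\le w$, are direct sums of motives $\mathbb F_\ell(q)[p]$. Let $\mathcal D\subset\mathcal T$ be the subclass in which only $p\le2q$ occurs. The localizing subcategory generated by $\mathbb F_\ell(q)$ is equivalent to $D(\mathbb F_\ell)$. Hence both classes are closed under extensions, retracts, filtered colimits, desuspension and tensor products. Membership is unchanged by maps with $(w+1)$-effective cofibre.

Call a space or spectrum **good** if its motive lies in $\mathcal D$ for every $\ell$ and $w$.

**Lemma 3.1.** *Let $E$ be 1-connective and 1-effective, and put $G=\Omega^\infty E$.*

1. *Let $\mathcal C=\mathcal T$ or $\mathcal D$, and let $P'\to P$ be a principal $G$-fibration. If $M(P),M(G)\in\mathcal C$, then $M(P')\in\mathcal C$.*
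2. *If $M(BG)\in\mathcal D$, then $M(G)\in\mathcal D$.*
3. *If $\ell$ is invertible on $E$, then all slices of the reduced motive $\widetilde M(G)$ vanish.*

*Proof.* The algebra $\Gamma=M(G)$ has $s_0\Gamma=\mathbb F_\ell$ by Lemma 2.2. Its slice filtration is a filtration by $\Gamma$-modules. The internal endomorphism object of $s_q\Gamma$ in effective motives receives no nonzero maps from 1-effective motives. So $\Gamma$ acts on $s_q\Gamma$ through the augmentation $\Gamma\to s_0\Gamma$.

Since $M(P)=M(P')\otimes_\Gamma\mathbb F_\ell$, the $q$-effective motives $M(P')\otimes_\Gamma f_q\Gamma$ filter $M(P')$ with quotients
$$M(P)\otimes s_q\Gamma.\tag{3.1}$$
This proves 1.

For 2, take $P'=*$ and $P=BG$, and induct on $q\le w$. For $q\ge1$, applying $s_q$ to the filtration gives a finite filtration of zero. Its deepest term is $s_q\Gamma$. Its other quotients are $s_q(M(BG)\otimes s_j\Gamma)$ with $j<q$, which lie in $\mathcal D$ by induction. Thus $s_q\Gamma[1]$, and hence $s_q\Gamma$, lies in $\mathcal D$.

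For 3, suppose $\widetilde M(G)$ is $q$-effective with $q\ge1$. Its tensor square is then $(q+1)$-effective, so multiplication by $\ell$ on $G$ induces $\ell=0$ on $s_q\widetilde M(G)$. This map is also invertible. The slice therefore vanishes, and we continue by induction. ∎

**Proposition 3.2.** *For $1\le q<p\le2q$, the space $\Omega^\infty\Sigma^{p,q}MGL$ is good.*

*Proof.* By Lemma 3.1(2), it suffices to treat $W=\Omega^\infty\Sigma^{2q,q}MGL$.

*Step 1: $M(W)\in\mathcal T$.* By Lemma 2.2 we may replace the spectrum by its truncation $(-)_{\le w}$. By (Q3), the resulting space is built by finitely many principal fibrations from finite products of spaces $K(\mathbb Z(t),2t)$. Apply (Q4) and Lemma 3.1(1).

*Step 2: $M(W)$ is a retract of an iterated filtered colimit of motives of smooth varieties.* By the projective bundle formula and (Q5), $W$ is a retract of the motivic group completion of $\mathcal F=\mathcal F_{\mathbb P^q}$.

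Let $\mathcal H_a$ be the Hilbert scheme of finite local complete intersections in $\mathbb A^a\times\mathbb P^q$ whose projection to $\mathbb A^a$ is an embedding. It is smooth, because such subschemes are unobstructed. The map $\operatorname{colim}_a\mathcal H_a\to\mathcal F$ is a motivic equivalence. Indeed, over an affine base its fibres are spaces of embeddings of a finite scheme in $\mathbb A^\infty$, and these are $\mathbb A^1$-contractible [EHKSY, §3.5].

Let $x\in\mathcal F(\mathbb R)$ be one point mapping to $(1:\dots:1)$. We claim that inverting $x$ already group-completes $\mathcal F$ motivically. The argument follows an idea in [BEHKSY].

Motivic localization is surjective on the sheaf $\pi_0$. So it suffices to show that, over a henselian local base $U$, every $Z\in\mathcal F(U)$ admits a $Z'$ with $Z\sqcup Z'$ connected by $\mathbb A^1$-homotopies to a multiple of $x$.

Each component of $Z$ is local and maps into a standard affine chart of $\mathbb P^q$. A linear homotopy makes this map constant at $(1:\dots:1)$. Now embed $Z$ in $\mathbb A^a_U$, with ideal $\mathfrak a$, and choose $g_1,\dots,g_a\in\mathfrak a$ giving a basis of $\mathfrak a/\mathfrak a^2$. The ideal contains a monic polynomial in each coordinate $t_i$. Adding a high power of it to $g_i$, we arrange that
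$$g_i=t_i^{d_i}+(\text{terms of total degree}<d_i).$$
Every system of this shape defines a finite syntomic scheme. Since $\mathfrak a=(g_1,\dots,g_a)+\mathfrak a^2$, ours has the form $Z\sqcup Z'$. The linear homotopy from $g_i$ to $\prod_{b=1}^{d_i}(t_i-b)$ preserves the shape and ends at a split cover. This proves the claim.

The motive of the group completion is therefore the algebra $M(\mathcal F)[x^{-1}]$. This is the telescope of multiplication by $x$ on $M(\mathcal F)$, which completes Step 2.

*Step 3: the degree bound.* Fix $t\le w$. Apply $CH_t(-)/\ell$ termwise to Bondarko's weight complex [Bo, So], and extend by colimits. This gives a colimit-preserving functor $h_t$ from effective mod $\ell$ motives to $D(\mathbb F_\ell)$.

The functor $h_t$ kills $(t+1)$-effective motives and Tate motives of weight less than $t$. It sends $\mathbb F_\ell(t)[p]$ to $\mathbb F_\ell[p-2t]$.

For a smooth variety $U$, choose a normal crossings compactification. The Gysin triangles express $M(U)$ as an iterated extension of motives $M(V)(i)[i]$, with $V$ smooth projective and $i\ge0$. So $h_tM(U)$ has no homology in positive degrees. By Step 2 the same holds for $h_tM(W)$. By Step 1, this says that only $p\le2t$ occurs in $s_tM(W)$. ∎

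Call a spectrum $E$ a **layer** if it is 1-connective, 2-effective and good, and $H\mathbb Q\wedge E=0$.

**Lemma 3.3.** *If $E$ is a layer, then $E_{\le w}$ is a finite iterated extension of spectra $F_{\le w}$, where each $F$ is a direct sum of spectra $\Sigma^{p,q}MGL$ with $1\le q<p\le2q$.*

*Proof.* By (Q3), the tower $I^{\wedge a}\wedge E$ expresses $E_{\le w}$ as a finite iterated extension of the truncations of the modules $MGL\wedge I^{\wedge a}\wedge E$. Let $N$ be one of these truncations.

For $q\le w$, the slice $s_q(H\mathbb Z\wedge_{MGL}N)$ is torsion, and its reduction modulo each prime is a sum of Tate motives of weight $q$. It therefore lies in the localizing subcategory generated by $\mathbb Z(q)$. Write
$$s_q(H\mathbb Z\wedge_{MGL}N)=C_q(N)\otimes\mathbb Z(q)[2q],\qquad C_q(N)\in D(\mathbb Z).$$
Goodness and (Q3) give $H_j(C_q(N)/\ell)=0$ for $j>0$. Since $C_q(N)$ is torsion, $H_jC_q(N)=0$ for $j\ge0$. Together with 1-connectivity, this gives
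$$H_jC_q(N)=0\quad\text{unless}\quad -q<j<0.\tag{3.2}$$

We need a Hurewicz statement. Let $N'=N'_{\le w}$ be an effective $MGL$-module for which the complexes $C_u(N')$, $u\le w$, are defined and $j$-connective. We claim that every class in $H_jC_q(N')$ is induced by a map $\Sigma^{2q+j,q}MGL\to N'$.

Tensoring the slice filtration of $MGL$ with $N'$ shows that $f_qN'$ has a finite filtration with quotients
$$L_{t-u}\otimes C_u(N')\otimes\Sigma^{2t,t}H\mathbb Z,\qquad q\le t\le w,\quad u\le t.$$
The top quotient has $u=t=q$. The group $\pi_{2q+j-1,q}$ of every quotient vanishes, because motivic cohomology of a field in weight $t-q$ vanishes above degree $2(t-q)$. So the class lifts, as claimed. The same filtration shows that $N'=0$ if all the $C_u(N')$ vanish.

Now start with $N$ and the least $j$ for which some $H_jC_q(N)$ is nonzero. Map a sum $F$ of modules $\Sigma^{2q+j,q}MGL$ onto the nonzero groups in degree $j$, and replace $N$ by the cofibre of $F_{\le w}\to N$. This kills $H_j$ and otherwise changes only $H_{j+1}$, extending it by a subgroup of a free abelian group. Repeat for $j+1,\dots,-1$.

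By (3.2), the remaining homology is then free and concentrated in degree zero. Choosing bases makes the next cofibre zero. Every cell used has $-q<j\le0$, as required. ∎

**Corollary 3.4.** *If $E$ is a layer, then $\Omega^\infty E$ is good and its reduced rational motive is zero.*

*Proof.* For $F$ as in Lemma 3.3, $\Omega^\infty F$ is a filtered colimit of finite products of the spaces in Proposition 3.2. By Lemma 2.2, $M(\Omega^\infty F_{\le w})\in\mathcal D$. Lemmas 3.3, 3.1(1) and 2.2 now give $M(\Omega^\infty E)\in\mathcal D$.

Over $\mathbb C$ the spectrum $E$ is torsion, by (Q7). There the stalks of $\Omega^\infty E$ are connected infinite loop spaces with torsion homotopy groups, so they are rationally acyclic. Finally, base change to $\mathbb C$ is conservative on rational motives, by transfer. ∎

## 4. The stable comparison

For a smooth real variety $X$ of dimension $d$, define a spectrum
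$$D(X;E)=\operatorname{fib}\Big(\operatorname{map}(X_+,E)\to\operatorname{map}^{C_2}(X(\mathbb C)_+,\mathrm{Re}\,E)\Big).$$
Both sources are compact, so $D(X;-)$ preserves colimits.

**Lemma 4.1.**

1. *If $\rho$ is invertible on $E$, then $D(X;E)=0$.*
2. *If $E$ is connective and $w$-effective, then $D(X;E)/\ell$ is $(w-2d-1)$-connective.*

*Proof.* The realization of $\rho$ is the inclusion of $S^0$ in the sign representation sphere, with cofibre $\Sigma C_{2+}$. If $\rho$ is invertible, the equivariant mapping spectrum is computed on geometric fixed points. Thus 1 is (Q7).

For 2, write $E/\rho$ for the cofibre of $E\to\mathbb G_m\wedge E$. Let $k/\mathbb R$ be finitely generated of transcendence degree $d$. We first show that
$$\pi_j(E/(\ell,\rho))(k)=0\qquad(j<w-d).\tag{4.1}$$

Suppose $E=H\mathbb Z\wedge\mathbb G_m^{\wedge q}\wedge V_+$, with $V$ smooth projective and $q\ge w$. By duality and the coniveau filtration, $\pi_j(E/\ell)(k)$ is computed from the groups
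$$H^{2a+q-j,\,a+q}(k(v);\mathbb F_\ell),$$
where $v$ runs over points of $V_k$ of dimension $a$.

The field $k(v)$ has virtual cohomological dimension at most $d+a$. By the norm residue theorem, multiplication by $\rho$ on its mod $\ell$ motivic cohomology is bijective in degrees greater than $d+a$ (see [BEØ, §2.3]). For $j<q-d$ the displayed groups lie in this range. This proves (4.1) in this case.

By (Q1), resolution of singularities and the Gysin triangles, (4.1) follows for all connective $w$-effective $H\mathbb Z$-modules. In particular it holds for the slices of a general $E$. Hence
$$\pi_j\big((f_qE)/(\ell,\rho)\big)(k)\to\pi_j\big(E/(\ell,\rho)\big)(k)$$
is surjective for all $q$ when $j<w-d$. Since $(f_qE)/(\ell,\rho)$ is $q$-effective, (Q6) gives (4.1).

Homotopy sheaves are unramified, so Nisnevich descent shows that $\operatorname{map}(X_+,E/(\ell,\rho))$ is $(w-2d)$-connective. Its topological counterpart is the suspension of a nonequivariant mapping spectrum from $X(\mathbb C)_+$ to a $w$-connective spectrum. Thus $D(X;E/\rho)/\ell$ is $(w-2d)$-connective.

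Apply this to every $\mathbb G_m^{\wedge i}\wedge E$ with $i\ge0$. We find that $D(X;E)/\ell\to D(X;E[\rho^{-1}])/\ell$ has $(w-2d)$-connective cofibre. Its target vanishes by 1. ∎

Consider the following condition on $X$:
$$\pi_j\big(D(X;\Sigma^{2q,q}MGL)/\ell\big)=0\quad\text{for all }j\ge0,\text{ all }q\text{ and all }\ell.\tag{$*$}$$

**Proposition 4.2.** *If $X$ satisfies $(*)$ and $E$ is a layer, then $\pi_jD(X;E)=0$ for $j\ge-1$.*

*Proof.* Fix $j\ge0$ and take $w>j+2d$. By Lemma 4.1(2), the functor $\pi_j(D(X;-)/\ell)$ has the same value on a connective spectrum and on its truncation $(-)_{\le w}$. By $(*)$ it vanishes on sums of spectra $\Sigma^{p,q}MGL$ with $p\le2q$. By Lemma 3.3 it vanishes on $E$.

It follows that $\pi_jD(X;E)$ is torsion-free for $j\ge-1$. But $\rho$ is invertible on $E_{\mathbb Q}$ by (Q7), so Lemma 4.1(1) shows that these groups are torsion. ∎

## 5. Cobordism of real quadrics

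**Theorem 5.1.** *If $Z$ is smooth projective of Rost type, then*
$$\pi_j\big(D(Z;\Sigma^{2q,q}MGL)/\ell\big)=0$$
*for all $j\ge-1$, all $q$ and all $\ell$.*

*Proof.* Put $H=H\mathbb F_\ell$. Give a cohomology class of bidegree $(p,t)$ the degree $\chi=p-2t$. Tate twists of Chow motives preserve $\chi$.

We shall see that the map from the mod $\ell$ motivic cohomology of $Z$ to the Bredon cohomology of $Z(\mathbb C)$ is injective. If $V$ is its cokernel, then
$$\pi_jD(Z;\Sigma^{2t,t}H)=V^{2t-j-1,\,t}.\tag{5.1}$$
So the range $j\ge-1$ corresponds to $\chi\le0$.

*Odd primes.* By transfer, the comparison map is a retract of the one for $Z_{\mathbb C}$. That map is a sum of Tate twists of $\mathbb F_\ell[\tau]\subset\mathbb F_\ell[\tau^{\pm1}]$, where $\tau$ has bidegree $(0,1)$. Thus $V$ lies in $\chi\ge2$. The assertion follows from (Q3) and Lemma 4.1(2).

From now on $\ell=2$.

*Step 1: the cokernel.* We have $H^{**}(\mathbb R)=\mathbb F_2[\tau,\rho]$, with $\rho$ of bidegree $(1,1)$. The Milnor operations $Q_i$ raise $\chi$ by one. They kill algebraic cycle classes and Thom classes, so by their Cartan formula they commute with Chow correspondences [V1, §§13–14]. We may therefore describe $V$, with its operations, one motivic summand at a time.

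The action on coefficients is
$$Q_i(\rho^a\tau^b)=\binom{b}{2^i}\rho^{a+2^{i+1}-1}\tau^{b-2^i}.\tag{5.2}$$
To see this, use the right unit $\tau\mapsto\tau+\rho\tau_0$ of the dual Steenrod algebra and the relations $\tau_i^2\equiv\rho\tau_{i+1}$ modulo the $\xi_j$. Where $\tau$ is invertible, the formula also holds for $b<0$, because $Q_i$ commutes with $\tau^{2^{i+1}}$.

For the summand $\mathbb Z$, the comparison map is injective. Its cokernel is the negative cone in the Bredon cohomology of a point. This occupies the bidegrees $t+2\le p\le0$, so it lies in $\chi\ge4$.

For the summand $R_k$, put $h=2^{k-1}$. An anisotropic real quadric has no real points, so its Bredon and étale cohomology agree. Yagita's theorem [Ya] says that $H^{**}(R_k)$ embeds in the étale cohomology
$$\mathbb F_2[\tau^{\pm1},\rho]/(\rho^{2h-1})$$
as the $\mathbb F_2[\tau,\rho]$-subalgebra generated by the classes
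$$\Big(\prod_{i\in J}Q_i\Big)(\rho^k\tau^{-1}),\qquad J\subset\{0,\dots,k-2\}.$$

Write monomials as $\rho^a\tau^{-c}$, so that $\chi=2c-a$. Let $\alpha(e)$ be the number of ones in the binary expansion of $e$. By (5.2), the generator indexed by $J$ has
$$c=1+\sum_{i\in J}2^i,\qquad\chi=2-k+|J|=1-\alpha(h-c).$$
The image is therefore spanned by the monomials with $c\le0$ together with those satisfying
$$0<c<h,\qquad\chi\le1-\alpha(h-c).$$
This span is a subalgebra, by the subadditivity of $\alpha$ and the relation $\rho^{2h-1}=0$.

A nonzero monomial with $\chi\le1$ has $c<h$. Put $e=h-c$, and identify $e$ with its set of binary digits, a subset of $\{0,\dots,k-2\}$. In degrees $\chi\le1$, the cokernel then has a basis indexed by the pairs
$$(e,\chi),\qquad e\subset\{0,\dots,k-2\},\qquad 2-|e|\le\chi\le1.\tag{5.3}$$
For $k\ge3$ there are classes with $\chi\le0$, so the analogue of the theorem for motivic cohomology is false.

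By (5.2), on a basis element with $\chi\le0$, the operation $Q_i$ deletes $i$ from $e$ if $i\in e$ and gives zero otherwise. For $i\ge k-1$, the result vanishes because it has $c>h$ and $\chi\le1$.

*Step 2: Koszul cancellation.* Give variables $v_1,v_2,\dots$ the degree $\chi=0$. We claim that
$$\Big(V\otimes\mathbb F_2[v_1,v_2,\dots],\ \sum_{i\ge1}v_iQ_i\Big)\tag{5.4}$$
has no cohomology in degrees $\chi\le0$. This depends only on $V$ in degrees $\chi\le1$, so only the summands (5.3) matter.

For $b\ge2$, let $\Lambda_b$ have as basis all subsets $e\subset\{0,\dots,k-2\}$, placed in degree $b-|e|$, with $Q_i$ acting by deletion of $i$. In degrees at most 1, the module (5.3) agrees with $\bigoplus_{b\ge2}\Lambda_b$.

The complex formed from $\Lambda_b$ is a sum of Koszul complexes on the regular sequence $v_1,\dots,v_{k-2}$. Its cohomology is supported on $e\subset\{0\}$, and hence in degrees at least $b-1\ge1$. This proves the claim.

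*Step 3: passage to cobordism.* The spectrum $MGL/2$ is a sum of $(2i,i)$-suspensions of $B=BPGL/2$, so it suffices to treat $B$. Let $\mathcal A$ be the motivic Steenrod algebra. By [Ho, Theorem 6.19],
$$H^{**}B=\mathcal A/\mathcal A(Q_1,Q_2,\dots).$$

The $Q_i$ generate an exterior algebra over $\mathbb F_2$, over which $\mathcal A$ is free as a right module. Indeed, the products $P^R\prod_{i\in J}Q_i$ form a left $\mathbb F_2[\tau,\rho]$-basis. This can be checked modulo $(\tau,\rho)$, where $\mathcal A$ has the form of an odd-primary Steenrod algebra. So $H^{**}B$ has a free Koszul resolution whose $s$-th term has a basis indexed by the monomials of degree $s$ in the $v_i$.

Give $v_i$ weight $2^i-1$. Let $H_s$ be the sum, over the monomials of degree $s$, of $\Sigma^{2t,t}H$, where $t$ is the weight of the monomial. There are finitely many summands of each weight, so this sum is also their product, and its cohomology is the $s$-th term of the resolution. Realizing the generators of the successive syzygies gives fibre sequences
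$$B_{s+1}\to B_s\to H_s,\qquad B_0=B.$$
The maps $H^{**}H_s\to H^{**}B_s$ are surjective, and the composites $H_s\to\Sigma H_{s+1}$ are $\sum v_iQ_i$.

Each $B_s$ is $s$-effective. Indeed, by induction it is effective and its slices are sums of motives $\mathbb Z/2^a(t)[p]$. A lowest nonzero slice $s_tB_s$ would give a nonzero mod 2 cohomology class of weight $t$. But $H^{**}H_s$ vanishes in weights less than $s$.

Thus $B_{\le w}$ has a finite filtration with quotients $(H_s)_{\le w}$. Apply $D(Z;\Sigma^{2q,q}-)$. The weights occurring in $V$ are bounded above. So for large $w$, (5.1) identifies the first page of the resulting spectral sequence with one weight component of (5.4). Step 2 gives
$$\pi_jD(Z;\Sigma^{2q,q}B_{\le w})=0\qquad(j\ge-1).$$
For fixed $j$ and $q$ and large $w$, Lemma 4.1(2) removes the truncation. ∎

**Corollary 5.2.** *Let $Z'\subset Z$ be smooth projective of Rost type, and put $X=Z\smallsetminus Z'$. Then $X$ satisfies $(*)$. Moreover, $\pi_jD(X;\Sigma^{2q,q}H\mathbb Q)=0$ for $j=0,-1$ and all $q$.*

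*Proof.* For an $MGL$-module $E$, purity and the Thom isomorphism give exact sequences
$$\pi_jD(Z;E)\to\pi_jD(X;E)\to\pi_{j-1}D(Z';\Sigma^{-2c,-c}E),$$
where $c$ is the codimension, taken componentwise. The first assertion follows from Theorem 5.1.

Rationally, the comparison maps for $Z$ and $Z'$ are retracts of those over $\mathbb C$, where the motives are pure Tate. They are bijective for $\chi=0$. Their targets vanish for odd $\chi$, and their sources vanish for $\chi>0$. Hence $\pi_jD(-;\Sigma^{2q,q}H\mathbb Q)$ vanishes on $Z$ and $Z'$ for $j=0,-1,-2$. Apply the same exact sequence. ∎

## 6. The unstable comparison

Write $\operatorname{Map}^{top}(X,Y)=\operatorname{Map}^{C_2}(X(\mathbb C),\mathrm{Re}\,Y)$. Mapping spaces in this section are unpointed.

**Theorem 6.1.** *Let $X$ be a smooth real variety satisfying $(*)$. Let $Y$ be a pointed, simply connected, 2-effective, good motivic space. Let $K$ be a finite product of spaces $K(\mathbb Q(q),p)$ with $q\ge2$ and $p\ge q+2$. If a pointed map $Y\to K$ induces an equivalence of rational motives, then*
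$$\begin{array}{ccc}
\operatorname{Map}(X,Y)&\longrightarrow&\operatorname{Map}^{top}(X,Y)\\
\downarrow&&\downarrow\\
\operatorname{Map}(X,K)&\longrightarrow&\operatorname{Map}^{top}(X,K)
\end{array}$$
*is homotopy cartesian.*

*Proof.* We construct a tower $\cdots\to P_1\to P_0=K$ under $Y$ with the following properties.

* Each $P_i$ is simply connected, 2-effective and good.
* The map $Y\to P_i$ is an equivalence on rational motives, and its fibre $F_i$ is $(i+1)$-connective.
* The map $P_{i+1}\to P_i$ is a principal $\Omega^\infty E_i$-fibration for a layer $E_i$.

The space $P_0$ has the first two properties by Lemmas 2.2 and 3.1(3).

*Construction.* Given $P_i$, put $m=i+1$ and
$$J=\operatorname{fib}(\Sigma_s^\infty Y\to\Sigma_s^\infty P_i),\qquad E_i=\sigma J.$$
The spectrum $J$ is $m$-connective and 2-effective. The motive of $E_i$ is the fibre of $M(Y)\to M(P_i)$, so $E_i$ is good. Its rational motive vanishes. Thus $E_i$ is a layer.

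Let $P_{i+1}$ be the fibre of the canonical map $P_i\to\Omega^\infty\Sigma E_i$. The canonical nullhomotopy on $Y$ gives a lift $Y\to P_{i+1}$, with fibre
$$F_{i+1}=\operatorname{fib}(F_i\to\Omega^\infty E_i).$$
By Lemma 2.2, Lemma 3.1(1) and Corollary 3.4, the space $P_{i+1}$ is 2-effective and good, and it has the same rational motive as $P_i$.

*Connectivity.* We must show that $F_i\to\Omega^\infty E_i$ is bijective on $\pi_m$ and surjective on $\pi_{m+1}$.

Define $J'$ in the same way as $J$, but in Nisnevich sheaves of spectra, before $\mathbb A^1$-localization. The spaces $Y$ and $P_i$ are simply connected. Classical homotopy excision and the Freudenthal theorem, applied on stalks, show that $\pi_mF_i\to\pi_mJ'$ is bijective and $\pi_{m+1}F_i\to\pi_{m+1}J'$ is surjective.

In particular $\pi_mJ'$ is strictly $\mathbb A^1$-invariant. By the stable connectivity theorem, $\pi_mJ=\pi_mJ'$, and $\pi_{m+1}J$ is the universal strictly $\mathbb A^1$-invariant sheaf under $\pi_{m+1}J'$. The cokernel of $\pi_{m+1}F_i\to\pi_{m+1}J$ is strictly $\mathbb A^1$-invariant, and $\pi_{m+1}J'$ maps to zero in it. So this cokernel vanishes.

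Finally, $J\to\omega E_i$ has $(m+2)$-connective cofibre by Lemma 2.1. Therefore $F_{i+1}$ is $(m+1)$-connective. The space $P_{i+1}$ is connected, and $\pi_1Y$ surjects onto its fundamental sheaf, so it is simply connected. This completes the construction.

*Comparison.* By Proposition 4.2 and Lemma 2.3, the map
$$\operatorname{Map}(X,\Omega^\infty\Sigma E_i)\to\operatorname{Map}^{top}(X,\Omega^\infty\Sigma E_i)$$
is injective on $\pi_0$ and bijective on all higher homotopy groups. It is thus an equivalence onto a union of components.

Both $\operatorname{Map}(X,-)$ and $\operatorname{Map}^{top}(X,-)$ preserve the fibre sequence defining $P_{i+1}$, the second by Lemma 2.3. Hence the comparison square for $P_{i+1}\to P_i$ is cartesian. By composition, so is the square for $P_i\to K$.

The connectivity of $Y\to P_i$ tends to infinity. The same holds after realization, on both underlying and fixed-point spaces, because these spaces are simply connected and realization preserves the connectivity of the cofibre. The Nisnevich site of $X$ has finite homotopy dimension, and $X(\mathbb C)$ is a finite $C_2$-complex up to homotopy. So both mapping spaces for $Y$ are the limits of those for the $P_i$. A limit of cartesian squares is cartesian. ∎

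## 7. Proofs of the main theorems

**Proof of Theorem C.** The space $BG$ is simply connected. The cofibres of $BSL_{r-1}\to BSL_r$ and $BSp_{2r-2}\to BSp_{2r}$ are the Thom spaces of the universal bundles, of ranks $r$ and $2r$. Starting from $BSL_1=BSp_0=*$, this shows that $BG$ is 2-effective.

The motive of $BG$ is the sum of the motives $\mathbb Z(t)[2t]$ dual to the monomials in the universal Chern classes. These classes are $c_2,\dots,c_r$ for $SL_r$, and $c_2,c_4,\dots,c_{2r}$ for $Sp_{2r}$. So $BG$ is good. By (Q4), the Chern classes define a map
$$BG\to K=\prod_iK(\mathbb Q(i),2i)$$
that is an equivalence on rational motives.

By Corollary 5.2, $X$ satisfies $(*)$, and $\operatorname{Map}(X,K)\to\operatorname{Map}^{top}(X,K)$ has nonempty connected fibres. By Theorem 6.1, the same is true of
$$\operatorname{Map}(X,BG)\to\operatorname{Map}^{top}(X,BG).$$
This map is therefore bijective on components.

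The components of the source classify algebraic $G$-bundles, by affine representability [AHW]. The $C_2$-space $\mathrm{Re}\,BG$ is $BG(\mathbb C)$, with fixed points $BG(\mathbb R)$. Since $H^1(\mathbb R,G)$ is trivial, it classifies Real $G(\mathbb C)$-bundles. ∎

The space $X_n(\mathbb C)$ consists of the vectors $x+iy$ with $x\cdot y=0$ and $|x|^2-|y|^2=1$. The homotopy
$$x+iy\longmapsto\sqrt{1+t^2|y|^2}\,\frac{x}{|x|}+ity$$
retracts it equivariantly onto $S^n$, on which conjugation acts trivially. Therefore
$$\operatorname{Map}^{top}(X_n,Y)\simeq\operatorname{Map}\big(S^n,(\mathrm{Re}\,Y)^{C_2}\big).\tag{7.1}$$
Also, $X_n$ is the complement of the quadric $\sum x_i^2=0$ in the projective quadric $\sum x_i^2=z^2$. So Corollary 5.2 and Theorem C apply to it.

**Proof of Theorem A.** By Theorem C and (7.1), projective $A_n$-modules of rank $r$ with a trivialized determinant correspond bijectively to oriented real vector bundles of rank $r$ on $S^n$.

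Let $n\ge2$. Then $A_n$ is factorial [Sw1], so every determinant can be trivialized. Its unit group is $\mathbb R^\times$, because the divisor at infinity is irreducible. Rescaling a trivialization by $\lambda>0$ is induced by the scalar automorphism $\lambda^{1/r}$. Isomorphism classes of modules are thus the orbits of oriented modules under reversal of orientation. The same description holds for bundles on the simply connected space $S^n$, and the bijection commutes with reversal.

For $n=1$, the ring $A_1$ is a Dedekind domain with Picard group $\mathbb Z/2$, generated by a module that realizes to the Möbius bundle. Both sides are then classified by rank and determinant. ∎

**Proof of Theorem B.** Part 1 follows from Theorem C, (7.1) and the equivalence $Sp_{2r}(\mathbb R)\simeq U(r)$.

For part 2, take $Y=\mathbb A^m\smallsetminus0\simeq S^{2m-1,m}$. For $m\ge3$ this space is simply connected, 2-effective and good. By (Q4), its fundamental class $Y\to K=K(\mathbb Q(m),2m-1)$ is an equivalence on rational motives. By [Fa2, Theorem 2.1], [AHW] and (7.1),
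$$\pi_0\operatorname{Map}(X_n,Y)=\mathrm{Um}_m(A_n)/E_m(A_n),\qquad\pi_0\operatorname{Map}^{top}(X_n,Y)=\pi_n(S^{m-1}).$$

By Theorem 6.1, it remains to examine the comparison map for $K$ on $\pi_0$ and $\pi_1$. It is a retract of the corresponding map over $\mathbb C$, where $X_n$ has reduced rational motive $\mathbb Q(b)[n]$ with $b=\lceil n/2\rceil$. The base point contributes nothing in these degrees. So we must consider
$$H^{p-n,\,m-b}(\mathbb C;\mathbb Q)\to H^{p-n}(\mathrm{pt};\mathbb Q),\qquad p=2m-1,\ 2m-2.$$

Take $p=2m-1$. The map is bijective if $n=2m-1$. Otherwise its target is zero, and its source is also zero unless $n=2m-2$. For $p=2m-2$, the target is zero unless $n=2m-2$.

The comparison map for $K$ therefore always has nonempty fibres, and these are connected if $n\ne2m-2$. By Theorem 6.1 the same holds for $Y$. ∎
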